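\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\Sg}{\mathfrak S}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fd}{\mathfrak d}
\newcommand{\eps}{\varepsilon}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\sumflat}{\sideset{}{^\flat}\sum}

\begin{document}

\title[Threefolds of bidegree $(1,2)$]{The Manin--Peyre conjecture for smooth threefolds of bidegree $(1,2)$ in $\PP^2\times\PP^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Manin and Peyre predicted an asymptotic formula for the number of rational points of bounded height on a Fano variety. We prove this formula for every smooth hypersurface of bidegree $(1,2)$ in $\PP^2\times\PP^2$ over $\Q$. This includes the threefold $x_0y_0^2+x_1y_1^2+x_2y_2^2=0$, for which Le Boudec found the order of magnitude. The main step is to average the singular series of a conic over a net of conics. For this we switch to complementary divisors of the discriminant, and then apply Poisson summation and a large sieve inequality for quartic fields.
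\end{abstract}

\maketitle

\section{Introduction}

The search for a geometric explanation of the density of rational points has guided much of the recent work on Diophantine equations. Let $V$ be a smooth Fano variety over $\Q$ with Picard rank $\rho$ and a dense set of rational points. Manin and his collaborators \cite{FMT} conjectured that, once accumulating subsets are removed, the number of rational points of anticanonical height at most $B$ is asymptotic to $cB(\log B)^{\rho-1}$. Peyre \cite{Pe} later predicted the value of $c$.

Hypersurfaces in a product of two projective spaces are a natural test of the case $\rho=2$. When the number of variables is large in terms of the bidegree, the circle method gives the conjecture, as was shown by Schindler \cite{Sch} and, for diagonal equations, by Blomer and Br\"udern \cite{BB}. Much less is known in small dimension. Browning and Heath-Brown \cite{BHB} proved the conjecture for the diagonal hypersurface of bidegree $(1,2)$ in $\PP^3\times\PP^3$ after removing a thin set. Bonolis, Browning and Huang \cite{BBH} treated certain hypersurfaces of the same bidegree in $\PP^1\times\PP^3$. In $\PP^1\times\PP^2$ one obtains quintic del Pezzo surfaces with a conic bundle, and Heath-Brown and Loughran \cite{HBL} proved the conjecture for these when the Galois action is general. Recent progress towards linear growth in $\PP^3\times\PP^3$ and $\PP^3\times\PP^2$ is due to Browning and Verzobio \cite{BV}.

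In this paper we consider the smooth hypersurfaces of bidegree $(1,2)$ in $\PP^2\times\PP^2$. They form the family 2.24 in the Mori--Mukai list of Fano threefolds. Le Boudec \cite{LB} proved upper and lower bounds of the expected order $B\log B$ for the member
\begin{equation}\label{eq:diag}
x_0y_0^2+x_1y_1^2+x_2y_2^2=0 .
\end{equation}
As far as we know, an asymptotic formula has not been obtained for any member of the family.

To state the result, let $Q_0,Q_1,Q_2$ be integral quadratic forms in $y=(y_0,y_1,y_2)$, and let $V\subset\PP^2\times\PP^2$ be given by
$$Q_x(y):=x_0Q_0(y)+x_1Q_1(y)+x_2Q_2(y)=0 .$$
The fibre of $V$ above $x$ is a conic $C_x$. It is singular when the cubic form $\Delta(x)=\det Q_x$ vanishes. Fix any two norms on $\R^3$, one for $x$ and one for $y$, and write both as $\|\cdot\|$. If a rational point is represented by primitive integer vectors $x,y$, its anticanonical height is $H(x,y)=\|x\|^2\|y\|$. A rational line in a singular fibre contains $\gg B^2$ points of height at most $B$, so we put
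$$N(B)=\#\{(x,y)\in V(\Q):\ \Delta(x)\neq0,\ H(x,y)\le B\}.$$
The local densities are
\begin{align*}
\sigma_\infty&=\lim_{t\to0^+}\frac1{2t}\operatorname{vol}\{(x,y)\in\R^6:\ \|x\|\le1,\ \|y\|\le1,\ |Q_x(y)|\le t\},\\
\sigma_p&=\lim_{n\to\infty}p^{-5n}\#\{(x,y)\bmod p^n:\ p\nmid x,\ p\nmid y,\ p^n\mid Q_x(y)\},
\end{align*}
and we write $\Sg=\prod_p\sigma_p$. Our main result is the following.

\begin{theorem}\label{thm:main}
Suppose that $V$ is smooth. Then, as $B\to\infty$,
$$N(B)\sim\tfrac14\,\sigma_\infty\Sg\,B\log B .$$
The constant $\frac14\sigma_\infty\Sg$ is positive and is the one predicted by Peyre.
\end{theorem}

In particular, no thin set has to be removed apart from the singular fibres. For \eqref{eq:diag} the constant is $\sigma_\infty/(4\zeta(2)\zeta(3))$. We obtain only the leading term, since the points with $\|x\|$ close to $\|y\|$ are estimated from above and not counted asymptotically.

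We now describe the plan of the paper. As in \cite{LB} and \cite{BHB}, we fix the smaller of the vectors $x,y$ and count the larger one. This reduction is made in Section \ref{sec:setup}. For fixed $y$ we count points of a plane lattice. For fixed $x$ we count points on a conic, using a decomposition of its zeros into classes which is due to Heath-Brown \cite{HBconic}. The version that we need is proved in Section \ref{sec:lemmas}.

The main difficulty is then to sum the singular series of $C_x$ over $|x|\le X$. As in the work of Frei, Loughran and Sofos \cite{FLS} on pencils of conics, this is essentially a sum of quadratic symbols over the divisors $d$ of $\Delta(x)$. Reciprocity relates $d$ to its complementary divisor (compare \cite{FI}, \cite{So}), which leaves the range $d\ll X^{3/2}$. Poisson summation just fails at the end of this range. However, the dual sum involves the number of points modulo $d$ on the intersection of two conics of the net, and we find cancellation in it by using the $L$-functions of the corresponding quartic fields. This calculation occupies Section \ref{sec:average}. We finish the count in Section \ref{sec:count} and identify the constant in Section \ref{sec:peyre}.

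\section{Setting up the proof of Theorem \ref{thm:main}}\label{sec:setup}

Implied constants may depend on the $Q_i$, on the norms and on $\eps$, which denotes an arbitrarily small positive number. We write $|\cdot|$ and $|\cdot|_p$ for the real and $p$-adic maximum norms, and $e(t)=e^{2\pi it}$. Doubling all the $Q_i$ changes neither $N(B)$ nor $\sigma_\infty\Sg$. We may therefore assume that $Q_x(y)=y^TM_xy$, where $M_x=\sum x_iM_i$ and the $M_i$ are integral and symmetric. Thus $\Delta(x)=\det M_x$. Put
$$\phi(y)=(Q_0(y),Q_1(y),Q_2(y)).$$

\begin{lemma}\label{lem:geom}
The forms $Q_i$ have no common zero in $\PP^2(\overline\Q)$. Hence they are linearly independent, and $\phi:\PP^2\to\PP^2$ is a finite morphism of degree $4$. The form $\Delta$ is non-zero and has no repeated factor.
\end{lemma}

\begin{proof}
At a common zero $y$, the three gradients $\nabla Q_i(y)$ are orthogonal to $y$. A linear relation between them would give a singular point of $V$. This proves the first two assertions, and Bertini's theorem then shows that $\Delta\ne0$.

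If $M_x$ has rank $2$ and $y$ spans its kernel, then $\nabla\Delta(x)$ is a non-zero multiple of $\phi(y)$. A repeated factor of $\Delta$ would therefore give a pencil of forms of rank one. This is impossible, because the sum of the squares of two independent linear forms has rank $2$.
\end{proof}

After a change of the variables $x$ in $GL_3(\Z)$ we may assume that $a_0=\Delta(1,0,0)\neq0$. The resultant $\fd(x_1,x_2)$ of $\Delta$ and $\partial\Delta/\partial x_0$ with respect to $x_0$ is then a non-zero binary form. We fix $p_0\ge\max(100,|a_0|)$ and a non-constant integral ternary form $R$ with the following property. If $P_0=\prod_{p\le p_0}p$, then $\phi$ is a finite morphism over $\Z[1/P_0]$, and it is \'etale above the set $R\neq0$.

We write $\delta(Q_x(y))$ for the Leray density on the hypersurface $Q_x(y)=0$, over $\R$ or over $\Q_p$. For $\Delta(x)\ne0$ and $y\neq 0$ define
$$\omega(x)=\int_{\|y\|\le1}\delta(Q_x(y))\,dy,\qquad \omega'(y)=\int_{\|x\|\le1}\delta(Q_x(y))\,dx,$$
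$$\sigma_p(x)=\int_{\Z_p^3\setminus p\Z_p^3}\delta(Q_x(y))\,dy,\qquad \Sg(x)=\prod_p\sigma_p(x).$$
The functions $\omega$ and $\omega'$ are continuous, and homogeneous of degrees $-1$ and $-2$. By Fubini's theorem,
\begin{equation}\label{eq:realfub}
\int_{\|x\|\le t}\omega(x)\,dx=\sigma_\infty t^2,\qquad \int_{\|y\|\le t}\omega'(y)\,dy=\sigma_\infty t,
\end{equation}
\begin{equation}\label{eq:pfub}
\sigma_p=\int_{\Z_p^3\setminus p\Z_p^3}\sigma_p(x)\,dx=(1-p^{-2})\int_{\Z_p^3\setminus p\Z_p^3}\frac{dy}{|\phi(y)|_p}.
\end{equation}
In particular $\sigma_p=(1-p^{-2})(1-p^{-3})$ for $p>p_0$, and $0<\sigma_\infty\Sg<\infty$.

By a \emph{solution} we mean a pair of primitive vectors $x,y\in\Z^3$ with $Q_x(y)=0$ and $\Delta(x)\ne0$. Let $\mathcal N(X,Y)$ be the number of solutions with $\|x\|\le X$ and $\|y\|\le Y$. The following three statements will be proved in Section \ref{sec:count}.

\begin{proposition}\label{prop:upper}
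For all $X,Y>0$ we have $\mathcal N(X,Y)\ll X^2Y$.
\end{proposition}

\begin{proposition}\label{prop:lines}
Fix $\kappa>0$. Uniformly for $B^\kappa\le Y\le B^{1/3-\kappa}$, the number of solutions with $Y<\|y\|\le2Y$ and $H(x,y)\le B$ is $(\sigma_\infty\Sg\log2+o(1))B$.
\end{proposition}

\begin{proposition}\label{prop:conics}
Fix $\kappa>0$. Uniformly for $B^\kappa\le X\le B^{1/3-\kappa}$, the number of solutions with $X<\|x\|\le2X$ and $H(x,y)\le B$ is $(2\sigma_\infty\Sg\log2+o(1))B$.
\end{proposition}

These imply the asymptotic formula. Indeed, sum the last two propositions over dyadic values of $Y$ and $X$. The solutions counted twice number $O(B^{1-3\kappa})$, by Proposition \ref{prop:upper}. A solution of height at most $B$ which is not counted at all satisfies
$$\|x\|\le B^\kappa,\quad\text{or}\quad\|y\|\le B^\kappa,\quad\text{or}\quad B^{1/3-\kappa}\le\|y\|\le B^{1/3+2\kappa}.$$
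These conditions make up $O(1+\kappa\log B)$ dyadic ranges for $\|x\|$ or $\|y\|$, and each range contributes $O(B)$ by Proposition \ref{prop:upper}. Every rational point gives four solutions, so
$$4N(B)=\Big(\frac13+\frac23+O(\kappa)+o(1)\Big)\sigma_\infty\Sg\,B\log B .$$
It remains to let $\kappa$ tend to $0$.

\section{Preliminary lemmas}\label{sec:lemmas}

We start with two standard facts. The first follows from \cite[Lemma 2]{HB84} and the second from \cite[Lemma 2]{MV}.

\begin{lemma}\label{lem:lattice}
Let $\Gamma\subset\R^2$ be a lattice whose shortest non-zero vector has length $s(\Gamma)$.
\begin{enumerate}
\item[(a)] A convex body of area $A$, symmetric about the origin, contains $O(1+A/\det\Gamma)$ primitive vectors of $\Gamma$.
\item[(b)] Let $\Omega$ be a star body whose radial function lies in $[1/C,C]$ and has Lipschitz constant at most $C$. With $T=t/s(\Gamma)$, the number of non-zero vectors of $\Gamma$ in $t\Omega$ is
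$$t^2\operatorname{area}(\Omega)/\det\Gamma+O_C(\min(T,T^2)).$$
\end{enumerate}
\end{lemma}

If (b) is applied to all the lattices $n\Gamma$ with $n\geq 1$, the errors sum to $O_C(T\log(2+T))$. This is the cost of imposing primitivity by M\"obius inversion.

For primitive $x\in\Z^3$ with $\Delta(x)\ne0$, let $G(x)$ be the greatest common divisor of the entries of $\adj M_x$. We set $G(nx)=G(x)$ for $n\geq 1$. For $x\in\Z_p^3\setminus p\Z_p^3$, let $G_p(x)$ be the largest power of $p$ dividing $\adj M_x$. For primitive $x$ we have
\begin{equation}\label{eq:G}
G(x)\mid\fd(x_1,x_2),\qquad G(x)^2\mid c_0\Delta(x),
\end{equation}
with a fixed integer $c_0\geq 1$, and likewise for $G_p$. The first relation holds because $G$ divides $\Delta$ and $\partial\Delta/\partial x_0=\operatorname{tr}(M_0\adj M_x)$. The second follows from $\adj\adj M_x=\Delta(x)M_x$ and the independence of the $M_i$.

\begin{lemma}\label{lem:disc}
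Let $x$ run over integer vectors with $|x|\le X$ and $\Delta(x)\ne0$.
\begin{enumerate}
\item[(a)] We have $\sum_xG(x)^{2/3}\ll X^{3+\eps}$.
\item[(b)] For $T\ge1$, the sum of $(G(x)^2/|\Delta(x)|)^{1/4}$ over primitive $x$ with $|\Delta(x)|\le T$ is $O(X^{2+\eps}T^{1/12})$.
\item[(c)] Let $p_0<Z\le X^{1/10}$. Call $x$ \emph{irregular} if $m^2\mid\Delta(x)$ for some $m\in(Z,X^{4/5}]$, or if $M_x$ has rank at most $1$ modulo some prime $p>Z$. There are $O(X^{3+\eps}Z^{-1/4})$ irregular vectors.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $x_1,x_2$. If $p^j\mid\Delta(x)$, then $x_0$ is within $p$-adic distance $|p^j/a_0|_p^{1/3}$ of one of the three roots of $\Delta(\cdot,x_1,x_2)$. Hence
\begin{equation}\label{eq:prog}
\{x_0: q\mid\Delta(x)\}\ \text{ lies in $O(q^\eps)$ progressions of difference $\gg q^{1/3}$},
\end{equation}
and three progressions suffice when $q$ is a prime power.

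In (a) it is enough to consider primitive $x$. By \eqref{eq:G}, each term in (a) is $O(X)$ and each term in (b) is $O(1)$. So the $O(X^2)$ vectors with $\fd(x_1,x_2)=0$ are acceptable in all three parts. For any other $x_1,x_2$ there are $O(X^\eps)$ possible values of $G$. For each of them, $x_0$ lies in $O(X^\eps)$ progressions of difference $h\gg G^{2/3}$. One progression contributes $O(G^{2/3}(X/h+1))=O(X)$ to (a). In (b), note that $|\Delta(x)|$ is at least the cube of the distance from $x_0$ to the real part of the nearest root. One progression therefore contributes
$$\ll1+G^{1/2}\sum_{1\le j\le T^{1/3}/h}(jh)^{-3/4}\ll T^{1/12}.$$

For (c), first consider the $x$ for which a prime $p>Z$ divides both $\Delta(x)$ and $\fd(x_1,x_2)\neq0$. Given $x_1,x_2$ there are $O(\log X)$ choices of $p$, and then $O(X/Z)$ choices of $x_0$. This covers the rank condition. Among the other $x$, those with $p^2\mid\Delta(x)$ for a prime $p\in(Z,X^{4/5}]$ number
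$$\ll X^2\sum_{Z<p\le X^{4/5}}(X/p^2+1)\ll X^3/Z,$$
by Hensel's lemma. In the remaining case $m$ has no prime factor above $Z$, and after passing to a divisor we may assume that $Z<m\le Z^2$. Let $\varrho(q)$ be the proportion of $x\bmod q$ with $q\mid\Delta(x)$. Separating the cases $p\mid\fd$ and $p\nmid\fd$ gives $\varrho(p^2)\ll p^{-2}$. With \eqref{eq:prog} we get $\varrho(p^{2j})\ll\min(p^{-2},p^{-2j/3})$. It follows that $\sum_m m^{1/4}\varrho(m^2)$ converges, so this case contributes $O(X^3Z^{-1/4})$.
\end{proof}

We turn to a single conic. For odd $p$ put $\chi_p(x)=0$ unless $M_x$ has rank $2$ modulo $p$. In that case $C_x$ reduces to a pair of lines, and we put $\chi_p(x)=1$ if they are defined over $\F_p$ and $\chi_p(x)=-1$ if they are not. We extend $\chi_d(x)$ completely multiplicatively to odd $d$. With $v=v_p(\Delta(x))$, let
$$r_p(x)=1+\chi_p(x)+\dots+\chi_p(x)^v .$$

A \emph{parametrization} of $C_x$ over a field is a vector of binary quadratic forms
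$$f(u)=\mathbf au_1^2+\mathbf bu_1u_2+\mathbf cu_2^2$$
such that the matrix $A$ with columns $\mathbf a,\mathbf b,\mathbf c$ satisfies $Q_x(Az)=D_f(z_1z_3-z_2^2)$ for some $D_f\ne0$. One exists whenever $C_x$ is smooth and has a point. It gives an isomorphism $\PP^1\to C_x$. All others have the form $t\,f\circ g$ with $t\neq0$ and $g\in GL_2$, and this operation multiplies $D_f$ by $t^2(\det g)^2$. Taking determinants and inverses gives
\begin{equation}\label{eq:adj}
4\Delta(x)(\det A)^2=D_f^3,\qquad \adj M_x=\frac{\Delta(x)}{D_f}\big(2\mathbf a\mathbf c^T+2\mathbf c\mathbf a^T-\mathbf b\mathbf b^T\big).
\end{equation}
Given a lattice $L$ in $\Q^2$ or $\Q_p^2$, let $f_L$ be obtained by writing $f$ in a basis of $L$ and scaling it to have coprime integral coefficients. The next lemma is a local form of Heath-Brown's decomposition \cite{HBconic}.

\begin{lemma}\label{lem:tree}
Let $x\in\Z_p^3$ with $v=v_p(\Delta(x))<\infty$, and let $f$ be a parametrization of $C_x$ over $\Q_p$. There is a set $\mathcal T_p$ of $\nu_p(x)\le\max(2,v+1)$ homothety classes of lattices in $\Q_p^2$ with the following property. For each point of $\PP^1(\Q_p)$ there is exactly one $L\in\mathcal T_p$ such that $p\nmid f_L(u)$, where $u$ is a primitive vector of $L$ representing the point. If $p$ is odd and $M_x$ has rank at least $2$ modulo $p$, then $\nu_p(x)\le r_p(x)$.
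\end{lemma}

\begin{proof}
The homothety classes of lattices are the vertices of the Bruhat--Tits tree. Its ends are the points of $\PP^1(\Q_p)$, and the edges at $L$ are the lines in $L/pL$. Call such an edge a \emph{root} at $L$ if $f_L$ vanishes on it modulo $p$. There are at most two roots at any vertex.

For $L=g\Z_p^2$ put $h(L)=|f\circ g|_p/|\det g|_p$, where we take the norm of the coefficients. Write $f_L=\mathbf au_1^2+\mathbf bu_1u_2+\mathbf cu_2^2$ in a basis $\mathbf e_1,\mathbf e_2$ of $L$. The neighbour $L'=\langle \mathbf e_1,p\mathbf e_2\rangle$ has
$$h(L')/h(L)=\max\big(p|\mathbf a|_p,\ |\mathbf b|_p,\ |\mathbf c|_p/p\big)\in\{p,1,1/p\}.$$
The ratio is $p$ exactly when the edge is not a root at $L$. If it is $1/p$, then $f_L\equiv\mathbf cu_2^2\pmod p$, and there is no other root at $L$. It follows that $\log h$ is convex along every path without backtracking. Moreover $h$ is bounded below, since $|D_f|_p/h(L)^2=|D_{f_L}|_p=|Q_x(\mathbf b)|_p\le1$.

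Let $\mathcal T_p$ be the set where $h$ is minimal. It is connected, and the roots at a vertex of $\mathcal T_p$ are precisely the edges of $\mathcal T_p$ at that vertex. So $\mathcal T_p$ is a path. Suppose that it contains the vertices $\langle \mathbf e_1,p^j\mathbf e_2\rangle$ for $0\le j\le n$, where $n\ge2$, and take $L$ to be the first of them. Since $h$ is constant on them, we have $p^n\mid\mathbf a$ and $p\nmid\mathbf b$. Then $p^n$ divides $D_{f_L}=2\mathbf a^TM_x\mathbf c$, while the last matrix in \eqref{eq:adj} is non-zero modulo $p$. Hence $n\le v$, which bounds $\nu_p(x)$. For each end there is exactly one vertex of $\mathcal T_p$ at which the ray to that end leaves $\mathcal T_p$ immediately. This is the stated property.

Now let $p$ be odd. If $\chi_p(x)=1$, then $r_p(x)=v+1\ge2$ and we are done. In the other cases it suffices to find a parametrization with no root, since by convexity the corresponding vertex is all of $\mathcal T_p$. If $v=0$, we can take $A\in GL_3(\Z_p)$. If $\chi_p(x)=-1$, then $Q_x$ is equivalent to $N(y_0,y_1)+\gamma p^vy_2^2$, with $N$ anisotropic modulo $p$ and $\gamma$ a unit. Solubility forces $v=2k$. Let $(f_0,f_1,f_2)$ be a parametrization of $N+\gamma y_2^2$ with no root. Then $f_2(u)$ is a unit for all primitive $u$, and we can take $(p^kf_0,p^kf_1,f_2)$.
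\end{proof}

\begin{lemma}\label{lem:local}
Let $x\in\Z_p^3$ with $v=v_p(\Delta(x))<\infty$.
\begin{enumerate}
\item[(a)] If $x'\equiv x\pmod{p^{v+3}}$, then $Q_{x'}$ and $Q_x$ are equivalent over $\Z_p$.
\item[(b)] If $p\nmid x$, then $\sigma_p(x)\ll(v+1)G_p(x)^{1/2}$.
\item[(c)] Let $p$ be odd. If $v=0$, then $\sigma_p(x)=1-p^{-2}$. If $\chi_p(x)\ne0$, then $C_x(\Q_p)\neq\emptyset$ if and only if $\chi_p(x)^v=1$, and $\sigma_p(x)=r_p(x)(1+O(1/p))$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), the matrix $M_x^{-1}M_{x'}$ is congruent to $1$ modulo $p^3$. Its square root $S\in GL_3(\Z_p)$, given by the binomial series, satisfies $S^TM_xS=M_{x'}$.

For (b) we may assume that $C_x(\Q_p)\neq\emptyset$. Every primitive zero lies in $A\Z_p^3$, where $A$ is the matrix of $f_L$ for some $L\in\mathcal T_p$. The zeros of $z_1z_3-z_2^2$ in $\Z_p^3$ have Leray measure $1+1/p$. By \eqref{eq:adj}, the zeros of $Q_x$ in $A\Z_p^3$ thus have measure
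$$(1+1/p)\,|\det A/D_{f_L}|_p\ll|D_{f_L}/\Delta(x)|_p^{1/2}\le G_p(x)^{1/2}.$$

In (c) the form is equivalent to $N(y_0,y_1)+\gamma p^vy_2^2$, where $\gamma$ is a unit and $N$ is either $y_0y_1$ or anisotropic modulo $p$. The criterion for solubility follows. In the first case $N$ represents $t\in\Z_p\setminus\{0\}$ with density $(1-1/p)(v_p(t)+1)$. In the second the density is $1+1/p$ or $0$, according as $v_p(t)$ is even or odd. We integrate over $y_2$, and multiply by $1-1/p$ to restrict to primitive $y$. The first case gives $\sigma_p(x)=(1-1/p)(v+1-(v-1)/p)$. The second gives $1-p^{-2}$ for even $v$ and $0$ for odd $v$.
\end{proof}

Let $N_x(Y)$ be the number of primitive zeros $y\in\Z^3$ of $Q_x$ with $\|y\|\le Y$. For a fixed $x$ with $\Delta(x)\neq0$ it is classical that
\begin{equation}\label{eq:oneconic}
N_x(Y)=\big(\tfrac12\omega(x)\Sg(x)+o(1)\big)Y\qquad(Y\to\infty);
\end{equation}
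see \cite{HB96}, or apply \cite{Pe} to $\PP^1$. We need to control the dependence on $x$.

\begin{lemma}\label{lem:conic}
Let $x$ be primitive with $|x|\asymp X$, $\Delta(x)\ne0$ and $C_x(\Q)\neq\emptyset$. Put $\nu(x)=\prod_p\nu_p(x)$, so that $\nu(x)\ll X^\eps$.
\begin{enumerate}
\item[(a)] We have
$$N_x(Y)\ll\nu(x)\log\Big(2+\frac{X^3}{|\Delta(x)|}\Big)\bigg(1+Y\Big(\frac{G(x)^2}{X|\Delta(x)|}\Big)^{1/4}\bigg).$$
\item[(b)] Let $Y_0(x)$ be the least norm of a non-zero integer zero of $Q_x$. If $|\Delta(x)|\ge\theta X^3$, then
$$N_x(Y)=\tfrac12\omega(x)\Sg(x)Y+O_\theta\Big(X^\eps\big(Y/Y_0(x)\big)^{1/2}\log(2+Y)\Big).$$
\end{enumerate}
\end{lemma}

\begin{proof}
Take a parametrization over $\Q$. For almost all $p$ the set $\mathcal T_p$ consists of the class of $\Z_p^2$. For each element of $\prod_p\mathcal T_p$ choose a lattice $L\subset\Q^2$ with these local classes. Lemma \ref{lem:tree} gives
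\begin{equation}\label{eq:classes}
N_x(Y)=\sum_L\#\{u\in\Z^2:\ f_L(u)\text{ is primitive},\ \|f_L(u)\|\le Y\},
\end{equation}
with $\nu(x)$ terms. By \eqref{eq:adj} we have $|D_{f_L}|\ge|\Delta(x)|/G(x)$.

Let $\mu_1\ge\mu_2\ge\mu_3$ be the absolute values of the eigenvalues of $M_x$. Then $\mu_1\asymp X$ and $\mu_3^2\ll|\Delta(x)|/X$. In suitable orthonormal coordinates $\pm Q_x$ is diagonal with entries $\alpha,\beta,-\gamma$, where $\alpha,\beta,\gamma$ are the $\mu_i$ in some order. After a real change of the variables $u$ with determinant $\pm1$, we have in these coordinates
\begin{equation}\label{eq:realparam}
f_L(u)=\pm\frac{|D_{f_L}|^{1/2}}2\Big(\frac{u_1^2-u_2^2}{\sqrt\alpha},\ \frac{2u_1u_2}{\sqrt\beta},\ \frac{u_1^2+u_2^2}{\sqrt\gamma}\Big).
\end{equation}
Put $U=Y(\mu_3/|D_{f_L}|)^{1/2}$, so that $U\ll Y(G(x)^2/(X|\Delta(x)|))^{1/4}$. If $\|f_L(u)\|\le Y$, then one of the three numerators is $O(U)$ and another is $O(U\sqrt{\mu_2/\mu_3})$. Hence $|u|^2\ll U\sqrt{\mu_2/\mu_3}$. The region so obtained lies either in a disc of area $O(U)$, or under a truncated hyperbola, where it is covered by $O(\log(2\mu_2/\mu_3))$ centred rectangles of area $O(U)$. Since $\mu_2/\mu_3\ll X^3/|\Delta(x)|$, part (a) follows from Lemma \ref{lem:lattice}(a).

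In (b) all the $\mu_i$ are $\asymp_\theta X$. By \eqref{eq:realparam}, there is a linear change of variables which takes the region $\|f_L(u)\|\le Y$ to $\sqrt Y\,\Omega$, where $\Omega$ is as in Lemma \ref{lem:lattice}(b) with $C\ll_\theta1$. It takes $\Z^2$ to a lattice whose shortest vector has length $\gg_\theta Y_0(x)^{1/2}$. The set of $u$ with $p\mid f_L(u)$ is $p\Z^2$ if $p\nmid2\Delta(x)$. For the other primes it is $p\Z^2$ or a union of at most two lattices of index $p$. Inclusion-exclusion at the primes dividing $2\Delta(x)$ produces $O(X^\eps)$ lattices, and we use M\"obius inversion at the rest. Thus \eqref{eq:classes} is a constant multiple of $Y$, up to the stated error. The constant is identified by \eqref{eq:oneconic}.
\end{proof}

The last two lemmas concern the Fourier transform of $\chi_d$. For $k\in\Z^3$ let $\lambda_k$ be the completely multiplicative function with $\lambda_k(p)=0$ if $p\le p_0$ or $p\mid k$, and otherwise
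$$\lambda_k(p)=\#\{y\in\PP^2(\F_p):\ \phi(y)=k\text{ in }\PP^2(\F_p)\}-1 .$$
Then $|\lambda_k(p)|\le3$. We use $\sum^\flat$ for a sum over squarefree integers coprime to $P_0$.

\begin{lemma}\label{lem:fourier}
If $d$ is squarefree and coprime to $P_0$, then
$$\sum_{x\bmod d}\chi_d(x)\,e\Big(\frac{k\cdot x}d\Big)=d\,\lambda_k(d).$$
In particular $\chi_p$ has mean zero for $p>p_0$.
\end{lemma}

\begin{proof}
The value $\lambda_k(p)$ is unchanged when $k$ is multiplied by a unit modulo $p$. By the Chinese remainder theorem we may therefore take $d=p$. For $p\nmid x$ the form $Q_x$ is non-zero modulo $p$, and $\#C_x(\F_p)=p+1+p\chi_p(x)$ whatever its rank. Thus, for all $x\in\F_p^3$,
$$p\chi_p(x)=\sum_{y\in\PP^2(\F_p)}\mathbf 1_{x\cdot\phi(y)=0}-(p+1)-p^2\mathbf 1_{x=0}.$$
At $k\ne0$ the Fourier transform of the right side is $p^2\lambda_k(p)$. At $k=0$ it is $p^2(p^2+p+1)-p^3(p+1)-p^2=0$.
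\end{proof}

The proof of the next lemma uses Linnik's device of raising a short sum to a high power before applying the large sieve; compare Duke and Kowalski \cite{DK}.

\begin{lemma}[Large sieve inequality]\label{lem:sieve}
There is a constant $c\in(0,1/4]$, depending only on the $Q_i$, such that for $2\le K\le D\le K^4$ and any complex numbers $|a_d|\le1$,
$$\sum_{0<|k|\le K}\bigg|\sumflat_{d\le2D}a_d\lambda_k(d)\bigg|\ll DK^{3-c}.$$
\end{lemma}

\begin{proof}
Call $(k,k')\in\Z^6$ \emph{general} if $R(k)R(k')\ne0$ and $\operatorname{Gal}(\overline\Q/\Q)$ acts transitively on the sixteen points of $\phi^{-1}(k)\times\phi^{-1}(k')$. The pull-back of the cover $\phi\times\phi$ to $(\mathbb A^3\setminus\{0\})^2$ is irreducible, since it is a $\mathbb G_m^2$-torsor over $\PP^2\times\PP^2$. So the pairs which are not general form a thin subset of $\mathbb A^6(\Q)$. By Cohen's theorem, such a set has $O(K^{11/2}\log K)$ integer points of size at most $K$; see \cite[\S\S3.3--3.4]{Se}.

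Let $(k,k')$ be general. Let $\pi_k$ be the permutation representation on $\phi^{-1}(k)$ with one trivial summand removed. Then $\lambda_k(p)=\operatorname{tr}\pi_k(\mathrm{Frob}_p)$ for $p\nmid P_0R(k)$. The vectors $(1,1,-1,-1)$, $(1,-1,1,-1)$, $(1,-1,-1,1)$ form a basis of $\pi_k$ which is permuted up to sign. Hence $\pi_k\otimes\pi_{k'}$ is a direct sum of representations induced from characters. By transitivity it has no invariant vector, so none of these characters is trivial. Therefore $L(s,\pi_k\otimes\pi_{k'})$ is a product of entire Hecke $L$-functions. It has degree $9$. Its conductor is $K^{O(1)}$, because the splitting field has bounded degree and is unramified outside $P_0R(k)R(k')$.

A comparison of Euler factors gives
$$\sum_n\frac{\lambda_k(n)\lambda_{k'}(n)}{n^s}=L(s,\pi_k\otimes\pi_{k'})E(s),$$
where $E(s)$ is holomorphic and $O(K^\eps)$ for $\operatorname{Re}s\ge3/4$. Here we use $p_0\ge100$. By Mellin inversion and the convexity bound there is a constant $C$ such that
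$$\sum_n\lambda_k(n)\lambda_{k'}(n)e^{-n/N}\ll K^CN^{3/4}.$$
For arbitrary $k,k'$ the same sum is $O(N^{1+\eps})$, since $\prod_{p>p_0}(1-9p^{-1-\eps})^{-1}$ converges.

Let $S_k$ be the inner sum in the lemma. Fix an integer $m\ge4C+2$ and put $N=(2D)^m$. Then $S_k^m=\sum_{n\le N}b_n\lambda_k(n)$ with $b_n\ll n^\eps$. Choose $|z_k|=1$ such that $z_kS_k^m=|S_k|^m$. Cauchy's inequality gives
\begin{align*}
\Big(\sum_k|S_k|^m\Big)^2&\ll N^{1+\eps}\sum_ne^{-n/N}\Big|\sum_kz_k\lambda_k(n)\Big|^2\\
&\ll N^{1+\eps}\big(K^{11/2}N+K^{6+C}N^{3/4}\big)\ll N^{2+\eps}K^{11/2}.
\end{align*}
By H\"older's inequality $\sum_k|S_k|\ll D^{1+\eps}K^{3-1/(4m)}$, and we may take $c=1/(5m)$.
\end{proof}

\section{Calculation of the average of $\Sg(x)$}\label{sec:average}

We shall need the average of $\Sg(x)$ and also that of a majorant for $\nu(x)G(x)^{1/2}$, so we treat a class of weights containing both. For each $p$ let $F_p$ be a non-negative function on $\{x\in\Z_p^3:\Delta(x)\ne0\}$, not identically zero. Write $v=v_p(\Delta(x))$. We call the family $(F_p)$ \emph{admissible} if the following conditions hold uniformly in $p$.
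\begin{description}
\item[F1] $F_p(x)=0$ if $p\mid x$ or $C_x(\Q_p)=\emptyset$. For $p\nmid x$, the value $F_p(x)$ depends only on the class of $Q_x$ over $\Z_p$.
\item[F2] $F_p(x)\ll(v+1)G_p(x)^{1/2}$ for $p\nmid x$.
\item[F3] For $p>p_0$ we have $F_p(x)=1$ if $v=0$, and $F_p(x)=r_p(x)(1+O(1/p))$ if $\chi_p(x)\neq0$.
\end{description}

\begin{proposition}\label{prop:average}
There is an $\eta>0$ with the following property. Let $(F_p)$ be admissible, let $F(x)=\prod_pF_p(x)$, and let $X\ge2$. Let $w$ be a smooth function supported in a fixed ball, whose derivatives of order $j$ are $O_j(X^{j\eta})$ for all $j\geq 0$. Suppose that $Q_\xi$ is indefinite and $|\Delta(\xi)|\ge X^{-\eta}$ for all $\xi$ in the support of $w$. Then
$$\sum_{x\in\Z^3}w\Big(\frac xX\Big)F(x)=2X^3\int_{\R^3}w(\xi)\,d\xi\ \prod_p\int_{\Z_p^3}F_p(x)\,dx+O(X^{3-\eta}),$$
and the product converges absolutely.
\end{proposition}

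\subsection*{Outline of the proof of Proposition \ref{prop:average}}
If we ignore small primes and square factors, then $F(x)$ is about $\sum_{d\mid\Delta(x)}\chi_d(x)$. Hilbert reciprocity shows that $d$ and $|\Delta(x)|/d$ give equal terms. We can therefore restrict to $d\ll X^{3/2}$, and this produces the factor $2$. The term $d=1$ gives the main term. For $d\asymp D$, Poisson summation and Lemma \ref{lem:fourier} lead to a sum of the shape
$$\frac{X^3}{D^2}\sum_{d\asymp D}\ \sum_{0<|k|\ll D/X}\lambda_k(d).$$
Its trivial size is $D^2$, which is as large as the main term when $D\asymp X^{3/2}$. In that range the sum over $k$ is long, and Lemma \ref{lem:sieve} saves a power of $X$. The factors that we have ignored are periodic in $x$, and we shall see that only small periods matter.

\subsection{Switching to the complementary divisor}
Fix a smooth function $\Phi$ on $(0,\infty)$ with $\Phi(t)+\Phi(1/t)=1$, and with $\Phi(t)=0$ for $t\ge2$. Let $\Delta(x)\ne0$. We call $p$ \emph{bad} for $x$ if $p\le p_0$ or if $M_x$ has rank at most $1$ modulo $p$. Write $|\Delta(x)|=b\Delta'$, where $b$ is the part composed of bad primes. For $p\mid\Delta'$ we have $F_p(x)=g_pr_p(x)$ with $g_p=1+O(1/p)$, where we take $g_p=1$ if $r_p(x)=0$. Then
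$$F(x)=\prod_{p\text{ bad}}F_p(x)\prod_{p\mid\Delta'}g_p\ \sum_{d\mid\Delta'}\chi_d(x).$$
Suppose that $Q_x$ is indefinite and that the first product is non-zero. Then $C_x$ is soluble at every place which does not divide $\Delta'$. A conic is insoluble at an even number of places, so Lemma \ref{lem:local}(c) gives $\chi_{\Delta'}(x)=1$. Hence $\chi_{\Delta'/d}(x)=\chi_d(x)$, and
\begin{equation}\label{eq:switch}
\sum_{d\mid\Delta'}\chi_d(x)=2\sum_{d\mid\Delta'}\chi_d(x)\,\Phi\bigg(\frac{d\sqrt b}{\sqrt{|\Delta(x)|}}\bigg).
\end{equation}

To separate the periodic factors we use finitely supported measures on $[1,\infty)$, multiplied by multiplicative convolution. Let $[t]$ denote the unit mass at $t$. For $p\mid P_0\Delta(x)$ define
$$\fm_{p,x}=\begin{cases}F_p(x)\,[p^{v/2}]&\text{if $p$ is bad},\\ g_p\sum_{j=0}^v\chi_p(x)^j\,[p^j]&\text{otherwise},\end{cases}$$
which has total mass $F_p(x)$. Let $\fm_x=\prod_p\fm_{p,x}$. By \eqref{eq:switch}, for every $x$ with $Q_x$ indefinite,
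\begin{equation}\label{eq:Fmeasure}
F(x)=2\int\Phi\big(t/\sqrt{|\Delta(x)|}\big)\,d\fm_x(t).
\end{equation}
Put $\fr_{p,x}=\fm_{p,x}$ for $p\le p_0$, and $\fr_{p,x}=\fm_{p,x}-[1]-\chi_p(x)[p]$ for $p>p_0$. For $n\ge1$ put
$$\fr^{(n)}_x=\prod_{p\mid nP_0}\fr_{p,x}\quad\text{if $v_p(\Delta(x))=v_p(n)$ for all $p\mid nP_0$},$$
and $\fr^{(n)}_x=0$ for all other $x\in\Z^3$. Expanding the product which defines $\fm_x$, we find that
\begin{equation}\label{eq:expand}
\fm_x=\sum_{n\ge1}\fr^{(n)}_x\sumflat_{(d,n)=1}\chi_d(x)\,[d].
\end{equation}
By F1 and Lemma \ref{lem:local}(a), the measure $\fr_x^{(n)}$ depends only on $x$ modulo $q_n=n^4P_0^3$. It is supported in $[1,n]$. By F2 and \eqref{eq:G}, its total variation is $O(n)$.

\subsection{Bounding the terms with large $n$}

\begin{lemma}\label{lem:tail}
For $p_0<Z\le X^{1/10}$ we have
$$\sum_{|x|\le X}\ \sum_{n>Z^6}|\fr_x^{(n)}|\big([1,X^{8/5}]\big)\ll X^{3+\eps}Z^{-1/16}.$$
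\end{lemma}

\begin{proof}
We may assume that $X$ is large. Only $x$ with $\Delta(x)\neq 0$ and divisors $n$ of $\Delta(x)$ occur, so the inner sum is always $O(X^\eps G(x)^{1/2})$. By H\"older's inequality and parts (a) and (c) of Lemma \ref{lem:disc}, the irregular $x$ contribute $O(X^{3+\eps}Z^{-1/16})$.

Now suppose that $x$ is not irregular. Let $m$ be the largest integer with $m^2\mid\Delta(x)$ and with no prime factor above $Z$. Then $m\le Z$, since otherwise $m$ would have a divisor in $(Z,Z^2]$. All bad primes are at most $Z$, so \eqref{eq:G} gives $G(x)\ll Z$. Write $n=n_1n_2$, where $n_1$ is the part composed of the primes $p\le p_0$ and the primes dividing $m$. Then $n_1\ll Z^3$.

A bad prime $p>p_0$ has $p^2\mid\Delta(x)$, so no prime $p\mid n_2$ is bad. Such a prime has either $v=1$, or else $p>X^{4/5}$ and $v\le3$. In both cases the part of $\fr_{p,x}$ in $[1,X^{8/5}]$ comes from $(g_p-1)([1]+\chi_p(x)[p])$, and has variation $O(1/p)$. For $n>Z^6$ it follows that
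$$|\fr_x^{(n)}|\big([1,X^{8/5}]\big)\ll X^\eps Z^{1/2}n_2^{-1/3}\ll X^\eps Z^{-1/2}.\qedhere$$
\end{proof}

Let $A_n$ be the mean, over $x$ modulo $q_n$, of the total mass of $\fr_x^{(n)}$. Apply the lemma with $Z$ large and $X=Z^{25}$, keeping only the terms with $Z^6<n\le2Z^6$. These have $q_n\le X$, so periodicity shows that the sum of $|A_n|$ over this range is $O(Z^{-1/16+\eps})$. Summing dyadically,
\begin{equation}\label{eq:Antail}
\sum_{n>Z^6}|A_n|\ll Z^{-1/16+\eps}.
\end{equation}
By the Chinese remainder theorem, the absolutely convergent series $\sum A_n$ is an Euler product. Since $\chi_p$ has mean zero,
\begin{equation}\label{eq:Euler}
\sum_{n\geq 1}A_n=\prod_{p\le p_0}\int_{\Z_p^3}F_p\ \prod_{p>p_0}\Big(1+\int_{\Z_p^3}(F_p-1-\chi_p)\Big)=\prod_p\int_{\Z_p^3}F_p .
\end{equation}

\subsection{Evaluating the sum over $d$}

Let $c$ be the constant in Lemma \ref{lem:sieve}, and put $\eta_0=c/100$.

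\begin{lemma}\label{lem:dsum}
Let $w$ be as in Proposition \ref{prop:average}, with $\eta\le\eta_0$. Let $1\le q,t\le X^{\eta_0}$ with $q$ an integer, and let $a\in\Z^3$. Then
$$\sumflat_{(d,q)=1}\ \sum_{x\equiv a\ (\mathrm{mod}\ q)}w\Big(\frac xX\Big)\chi_d(x)\,\Phi\bigg(\frac{dt}{\sqrt{|\Delta(x)|}}\bigg)=\frac{X^3}{q^3}\int_{\R^3}w+O(X^{3-c/10}).$$
\end{lemma}

\begin{proof}
We may assume that $X$ is large. Put $w_d(\xi)=w(\xi)\Phi(dtX^{-3/2}|\Delta(\xi)|^{-1/2})$. This vanishes unless $d\ll X^{3/2}$, its derivatives of order $j$ are $O_j(X^{j\eta_0})$, and $w_1=w$. By Poisson summation modulo $dq$ and Lemma \ref{lem:fourier}, the sum over $x$ equals
$$\frac{X^3}{q^3d^2}\sum_{k\in\Z^3}\lambda_k(d)\,e\Big(\frac{\bar d\,k\cdot a}q\Big)\,\widehat w_d\Big(\frac{Xk}{dq}\Big),\qquad d\bar d\equiv1\pmod q.$$
Since $\lambda_0(d)=0$ for $d>1$, the terms with $k=0$ give exactly the main term.

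Consider the terms with $k\ne0$ and $D\le d<2D$. Integration by parts shows that those with $|k|>K:=DqX^{2\eta_0-1}$ are negligible. Estimated trivially, the rest contribute
$$\ll X^{3+\eps}q^{-3}D^{-1}K^3=D^2X^{6\eta_0+\eps}.$$
This is acceptable if $D\le X^{7/5}$.

If $D>X^{7/5}$, then $X^{2/5}\le K\le D\le K^4$. Split the values of $d$ according to their class modulo $q$, and into $J=\lceil X^{c/5}\rceil$ intervals of equal length. For $|k|\le K$, the function $(D/d)^2\widehat w_d(Xk/(dq))$ is bounded, and its derivative with respect to $\log d$ is $O(X^{2\eta_0})$. Replacing it on each interval by its value at the left endpoint costs $O(D^2X^{8\eta_0+\eps}/J)$ in total. After this the weight is independent of $d$ on each of the at most $qJ$ pieces. Lemma \ref{lem:sieve} bounds their total contribution by $O(qJD^2X^{6\eta_0}K^{-c})$. Both errors are $O(X^{3-c/5+8\eta_0+\eps})$, and the lemma follows on summing over dyadic $D$.
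\end{proof}

\subsection{Conclusion of the proof of Proposition \ref{prop:average}}
We may assume that $X$ is large. Take $Z=X^{c/3000}$, and insert \eqref{eq:Fmeasure} and \eqref{eq:expand} into the sum over $x$. The factor $\Phi$ restricts all the measures to $t\ll X^{3/2}$. By Lemma \ref{lem:tail}, applied with a constant multiple of $X$, the terms with $n>Z^6$ contribute $O(X^{3+\eps}Z^{-1/16})$.

For $n\le Z^6$ we have $q_n\ll Z^{24}$, so $q_n\le X^{\eta_0}$. We split $x$ into classes $a$ modulo $q_n$ and apply Lemma \ref{lem:dsum} to each atom of $\fr_a^{(n)}$. These terms give
$$2X^3\int_{\R^3}w\ \sum_{n\le Z^6}A_n+O\Big(X^{3-c/10}\sum_{n\le Z^6}nq_n^3\Big).$$
The error is $O(X^{3-c/10}Z^{84})=O(X^{3-c/20})$. In view of \eqref{eq:Antail} and \eqref{eq:Euler}, the proposition holds with $\eta=c/50000$. \qed

\section{Counting along the two fibrations}\label{sec:count}

For primitive $y$ let $\Lambda_y=\{x\in\Z^3:x\cdot\phi(y)=0\}$, and let $g(y)$ be the greatest common divisor of the $Q_i(y)$. By Lemma \ref{lem:geom} and the Nullstellensatz, $g(y)$ divides a fixed integer and $|\phi(y)|\asymp|y|^2$. The determinant of $\Lambda_y$ is the Euclidean length of $\phi(y)/g(y)$, so
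\begin{equation}\label{eq:det}
\det\Lambda_y\asymp|y|^2 .
\end{equation}

\subsection{The upper bound}

\begin{lemma}\label{lem:nearsing}
Let $Y\ge X\ge2$ and $\theta>0$. The number of solutions with $X<\|x\|\le2X$, $\|y\|\le Y$ and $|\Delta(x)|\le\theta X^3$ is $O\big((\theta+X^{-\eta})^{1/20}X^2Y\big)$.
\end{lemma}

\begin{proof}
Put $F_p(x)=0$ if $p\mid x$ or $C_x(\Q_p)=\emptyset$. Otherwise put $F_p(x)=(v+2)G_p(x)^{1/2}$ if $p$ is bad for $x$, and $F_p(x)=r_p(x)$ if it is not. This family is admissible. By Lemma \ref{lem:tree}, we have $\nu(x)G(x)^{1/2}\le F(x)$ for every $x$ which occurs in a solution. Since $Y\ge X$, the term $1$ in Lemma \ref{lem:conic}(a) can be omitted.

Consider the $x$ with $\vartheta X^3<|\Delta(x)|\le2\vartheta X^3$, where $2X^{-\eta}\le\vartheta\ll1$. The signature of $Q_\xi$ is locally constant where $\Delta(\xi)\neq0$. So the indefinite forms in this range can be detected by a majorant $w$ which satisfies the hypotheses of Proposition \ref{prop:average} and is supported on $\vartheta/2\le|\Delta(\xi)|\le4\vartheta$. Integration in $\xi_0$ shows that $\int w\ll\vartheta^{1/3}$. These $x$ therefore contribute
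$$\ll\log(2+1/\vartheta)\,\frac{Y}{\vartheta^{1/4}X}\,\big(\vartheta^{1/3}X^3+X^{3-\eta}\big)\ll\vartheta^{1/20}X^2Y .$$
We sum this over dyadic $\vartheta\le\theta$. The remaining $x$ have $|\Delta(x)|\ll X^{3-\eta}$. By Lemmas \ref{lem:conic}(a) and \ref{lem:disc}(b), they contribute $O(X^{2-\eta/12+\eps}Y)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:upper}]
If $Y\le X$, then Lemma \ref{lem:lattice}(a) and \eqref{eq:det} give
$$\mathcal N(X,Y)\ll\sum_{0<\|y\|\le Y}X^2/|y|^2\ll X^2Y.$$
If $Y>X$, we sum Lemma \ref{lem:nearsing} over dyadic ranges, with $\theta$ a large constant. Each of the finitely many $x$ with $\|x\|\le4$ contributes $O(Y)$, by \eqref{eq:oneconic}.
\end{proof}

\subsection{Counting on lines}

\begin{proof}[Proof of Proposition \ref{prop:lines}]
Let $y$ be primitive with $Y<\|y\|\le2Y$. By Lemma \ref{lem:lattice}(b), the number of primitive $x\in\Lambda_y$ with $\|x\|^2\le B/\|y\|$ is
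\begin{equation}\label{eq:oneline}
\frac{g(y)\omega'(y)}{\zeta(2)}\,\frac B{\|y\|}+O\Big(\frac{(B/Y)^{1/2}\log B}{s(\Lambda_y)}\Big).
\end{equation}
By Lemma \ref{lem:lattice}(a), both this number and the main term are $O(B/Y^3)$. At most six of these $x$ have $\Delta(x)=0$, unless the line $x\cdot\phi(y)=0$ is a component of the curve $\Delta=0$. As $\phi$ is finite, this happens for only $O(1)$ vectors $y$. So the condition $\Delta(x)\neq0$ changes the total by $O(Y^3+B/Y^3)=o(B)$.

Put $X_0=YB^{-\kappa/2}$. We claim that only $O(Y^3B^{-\kappa/2})$ vectors $y$ have $s(\Lambda_y)\le X_0$. Such a $y$ lies on $C_x$ for some primitive $x$ with $|x|\le X_0$. The conics with $\Delta(x)\neq0$ account for $O(X_0^2Y)$ vectors, by Proposition \ref{prop:upper}. There are $O(X_0^2)$ singular conics, and one with no rational component has a single rational point. The components of the singular conics of the net lie on a fixed curve in the dual plane, so $O(T^2)$ of them are rational lines of height at most $T$. A rational component of $C_x$ has height $T\ll X_0$, by Gauss's lemma, and it contains $O(1+Y^2/T)$ of our vectors $y$. The singular conics thus account for $O(X_0^2+X_0Y^2)$ vectors, which proves the claim.

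These $y$ contribute $O(B^{1-\kappa/2})$ both to the count and to the sum of the main terms. For the other $y$, the errors in \eqref{eq:oneline} sum to $O(B^{(1+\kappa)/2}Y^{3/2}\log B)=O(B^{1-\kappa}\log B)$. Finally, $g$ is periodic on primitive vectors and $Y\ge B^\kappa$. Hence \eqref{eq:pfub} and \eqref{eq:realfub} give
$$\frac1{\zeta(2)}\sum_y\frac{g(y)\omega'(y)}{\|y\|}=(\Sg+o(1))\int_{Y<\|y\|\le2Y}\frac{\omega'(y)}{\|y\|}\,dy=\sigma_\infty\Sg\log2+o(1).\qedhere$$
\end{proof}

\subsection{Counting on conics}

\begin{proof}[Proof of Proposition \ref{prop:conics}]
We must sum $N_x(B/\|x\|^2)$ over primitive $x$ with $X<\|x\|\le2X$ and $\Delta(x)\neq0$. Fix a small $\theta>0$. By Lemma \ref{lem:nearsing}, the terms with $|\Delta(x)|\le\theta X^3$ contribute $O(\theta^{1/20}B)+o(B)$.

For the other terms we use Lemma \ref{lem:conic}(b). If $C_x(\Q)=\emptyset$, then both $N_x$ and $\omega(x)\Sg(x)$ vanish, by the Hasse--Minkowski theorem. Proposition \ref{prop:upper} shows that $O(X^2T)$ vectors $x$ have $Y_0(x)\le T$. We use this for dyadic $T\le X$ and the trivial bound $O(X^3)$ for the rest, and obtain $\sum_xY_0(x)^{-1/2}\ll X^{5/2}$. So the errors in Lemma \ref{lem:conic}(b) sum to $O_\theta(B^{1/2+\eps}X^{3/2})=o(B)$.

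The main terms sum to
$$\frac B{2X^3}\sum_{x\text{ primitive}}w_\theta\Big(\frac xX\Big)\Sg(x),\qquad w_\theta(\xi)=\frac{\omega(\xi)}{\|\xi\|^2}\,\mathbf 1_{1<\|\xi\|\le2,\ |\Delta(\xi)|>\theta}.$$
The function $w_\theta$ is Riemann integrable, and it is supported on a compact set of non-singular indefinite forms. By Lemma \ref{lem:local}, the functions $F_p(x)=\mathbf 1_{p\nmid x}\,\sigma_p(x)/(1-p^{-2})$ form an admissible family. Since $\Sg(x)\geq0$, we may approximate $w_\theta$ from above and below by fixed smooth functions. Proposition \ref{prop:average} and \eqref{eq:pfub} then show that the main terms sum to $(\Sg\int w_\theta+o(1))B$. By \eqref{eq:realfub}, the integral $\int w_\theta$ tends to $2\sigma_\infty\log2$ as $\theta\to0$. This completes the proof.
\end{proof}

\section{Comparison with Peyre's constant}\label{sec:peyre}

The constant predicted in \cite{Pe} is $\alpha(V)\tau(V)$, where $\alpha(V)$ depends on the effective cone and $\tau(V)$ is a Tamagawa number. The second projection makes $V$ the projective bundle of the kernel of $\phi:\mathcal O^3\to\mathcal O(2)$ on $\PP^2$. Thus $V$ is rational over $\Q$ and satisfies weak approximation. Its geometric Picard group is $\Z^2$ with trivial Galois action, so no cohomological factor appears.

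The generators $\mathcal O(1,0)$ and $\mathcal O(0,1)$ define fibrations over surfaces. They are therefore effective but not big, and they span the effective cone. Since $-K_V=\mathcal O(2,1)$,
$$\alpha(V)=\int_0^\infty\!\!\int_0^\infty e^{-2s-t}\,ds\,dt=\frac12 .$$

The Tamagawa measures of a biprojective hypersurface are obtained from the Leray measure on its affine cone by dividing out the two scalings; see \cite[\S3]{Sch}. At a prime $p$, the pairs of primitive vectors form a $(\Z_p^\times)^2$-torsor over $V(\Q_p)$. The volume of $V(\Q_p)$ is thus $(1-1/p)^{-2}\sigma_p$, and the convergence factor is $(1-1/p)^2$. At the real place, the fibres of the region $\|x\|,\|y\|\le1$ have weight $\int_{-1}^1\int_{-1}^1|s|\,ds\,dt=2$, so the volume of $V(\R)$ is $\sigma_\infty/2$. Therefore
$$\alpha(V)\tau(V)=\frac12\cdot\frac{\sigma_\infty}2\prod_p\sigma_p=\frac14\,\sigma_\infty\Sg .$$
This is the constant found in Section \ref{sec:setup}, and the proof of Theorem \ref{thm:main} is complete.

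\end{document}
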